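\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Sig}{{\Sigma}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\pt}{{\mathrm{pt}}}
\newcommand{\eu}{{\mathsf e}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\proofend}{\hfill$\Box$\bigskip}

\begin{document}

\title{Exact asymptotics of Welschinger invariants\\ of real Del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study real Del Pezzo surfaces of degree at least two with connected real part, the sphere of degree two excepted. For the multiples of every real nef and big divisor we obtain a complete asymptotic expansion of the purely real Welschinger invariants, and we show that these invariants are exponentially smaller than the Gromov-Witten invariants.
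\end{abstract}

\section{Introduction}

Let $D$ be a real divisor on a real Del Pezzo surface $\Sig$. The Gromov-Witten invariant $GW_{\Sig,D}$ counts the complex rational curves in $|D|$ through $c_1(\Sig)\cdot D-1$ generic points. When the points are real, the Welschinger invariant $W_{\Sig,D}$ \cite{W} counts the real curves among them, with signs given by the parity of the number of solitary nodes. Itenberg, Kharlamov and Shustin proved for ample $D$ that
\begin{equation}\label{old}
\log W_{\Sig,nD}=\log GW_{\Sig,nD}+O(n)=(c_1(\Sig)\cdot D)\,n\log n+O(n),
\end{equation}
first for tautological real toric Del Pezzo surfaces \cite{IKS1}, then for the sphere and three of its blow-ups \cite{IKS2}, and later for almost all real Del Pezzo surfaces of degree $\ge2$ \cite{IKS3}. These results determine $W_{\Sig,nD}$ up to a factor $e^{O(n)}$. For complex plane curves much finer asymptotics are known, see \cite{DI,GTX}.

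The present paper determines this factor for all the surfaces with connected real part in \cite[Theorem 2.2]{IKS3}. They include the four surfaces of \cite{IKS2} and non-toric surfaces of degrees $5$, $4$, $3$ and $2$. We prove that, for every real ample $D$,
$$
W_{\Sig,nD}\sim C(D)\,\bigl(n\,c_1(\Sig)\cdot D-2\bigr)!\;e^{n\lambda(D)}\,n^{-1-\rho/2},
$$
where $\rho$ is the real Picard number, $C(D)>0$, and $\lambda$ is real-analytic and concave. We also prove that $\log GW_{\Sig,nD}-\log W_{\Sig,nD}$ is of order exactly $n$, so the first error term in (\ref{old}) is optimal.

The proof starts from Solomon's open WDVV relations, established by X.~Chen \cite{Ch,CZ}. They become linear after inversion of the generating function. This link between open WDVV equations and Dubrovin's periods \cite{Du} is known in the theory of Frobenius manifolds, see \cite{AL} and the references there, and \cite{BB} for the related Virasoro constraints. The main work is to control the singularities of the generating function for \emph{every} direction $D$. For this we combine the linear system with the non-negativity of Welschinger invariants, both on $\Sig$ and on its blow-up at a real point. We do not treat surfaces of degree one or the sphere of degree two, where we lack the non-negativity on the blow-up, nor surfaces with disconnected real part.

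\section{Differential system}\label{system}

Up to deformation, the Del Pezzo surfaces $\Sig$ under consideration are:
\begin{itemize}
\item the plane blown up at $a$ real points and $b$ pairs of conjugate points, $a+2b\le7$;
\item the quadric with real part a torus, blown up at up to three conjugate pairs;
\item the quadric with real part a sphere, blown up at up to two conjugate pairs.
\end{itemize}
Write $c=c_1(\Sig)$ and $k_B=c\cdot B$, and omit $\Sig$ from the notation for the invariants. Let $B\mapsto\overline B$ be the action of the real structure on $\Pic(\Sig)$, let $\Lambda$ be its fixed lattice, $V=\Lambda\otimes\R$ and $\rho=\dim V$. Gradients on $V$ are taken with respect to the intersection form. A class $B$ with a non-zero invariant contains an irreducible curve. Hence its norm is $O(k_B)$, and it is nef if $k_B\ge2$.

Let $\widetilde\Sig$ be the blow-up of $\Sig$ at a generic real point. We use two positivity results.
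\begin{enumerate}
\item[(P1)] If $D\in\Lambda$ is nef and big, then $W_D>0$ and (\ref{old}) holds \cite[Theorem 2.2]{IKS3}. The remaining classes have invariant $0$ or $1$.
\item[(P2)] The purely real invariants of $\widetilde\Sig$ are non-negative. For $c^2\ge3$ this is (P1). For $c^2=2$, the surface $\widetilde\Sig$ is the plane blown up at $8-2b$ real points and $b\le3$ conjugate pairs, and this is \cite[Corollary 7.6]{Br}.
\end{enumerate}
Everything from here to Lemma~\ref{linear} inclusive applies to $\widetilde\Sig$ as well as to $\Sig$.

Put $g_B=GW_B/(k_B-1)!$. For $a\in H^2(\Sig)$ and $k=k_B\ge4$, the recursion of \cite{KM}, symmetrized, reads
\begin{multline}\label{km}
2(k-1)(k-2)(k-3)\,a^2g_B\\
=\sum_{B_1+B_2=B}(B_1\cdot B_2)\bigl[a_1^2l_2+a_2^2l_1-(a_1l_2-a_2l_1)^2\bigr]g_{B_1}g_{B_2},
\end{multline}
where $a_i=a\cdot B_i$, $k_i=k_{B_i}$ and $l_i=k_i-1$. Taking $a=c$, we see that the numbers $G_k=k^2\sum_{k_B=k}g_B$ satisfy $G_k\le C\sum_{k_1+k_2=k}G_{k_1}G_{k_2}$. So they grow at most exponentially.

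For a character $q\colon B\mapsto q^B\in\C^*$ of $\Pic(\Sig)$, let $\star$ be the small quantum product on $H=\C\oplus H^2(\Sig;\C)\oplus\C\,\pt$. Thus, for $a,b\in H^2$,
\begin{align*}
a\star b&=(a\cdot b)\,\pt+\sum_{k_B=1}(a\cdot B)(b\cdot B)GW_Bq^B\,B+\sum_{k_B=2}(a\cdot B)(b\cdot B)GW_Bq^B,\\
a\star\pt&=\sum_{k_B=2}(a\cdot B)GW_Bq^B\,B+\sum_{k_B=3}(a\cdot B)GW_Bq^B .
\end{align*}
Denote by $\langle\ ,\ \rangle$ the Poincar\'e pairing, and by $\mu$ the skew operator equal to $-1,0,1$ on the three summands of $H$. If $\partial^q_a$ is the derivation $q^B\mapsto(a\cdot B)q^B$, a count of degrees gives
\begin{equation}\label{comm}
\partial^q_a(c\,\star)=a\star{}+[a\,\star,\mu].
\end{equation}

From now on, to $t\in V$ we attach the character $q^B=(-1)^{B^2+B\cdot\overline B}e^{t\cdot(B+\overline B)}$. For this character, $Q=\R\oplus V\oplus\R\,\pt$ is a subalgebra of $H$. Let $W_{B,l}$ be the Welschinger invariant with $l$ pairs of conjugate points, and put
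$$
\Omega=\sum_{B,l}W_{B,l}\,e^{t\cdot B}\frac{u^{k_B-1-2l}}{(k_B-1-2l)!}\frac{s^l}{l!},
\qquad F=\frac18\sum_Bg_B\,q^B(-2s)^{k_B-1}.
$$
Subscripts will denote derivatives in the coordinates $(t,u,s)$. In this notation the two relations of \cite[Theorem 1]{CZ} state that, for $a,b\in V$,
\begin{align}
(a\cdot b)\Omega_{su}&=\Omega_{au}\Omega_{bu}-\Omega_{ab}\Omega_{uu}+\nabla F_{ab}\cdot\nabla\Omega_u+F_{abs},\label{s1}\\
(a\cdot b)\Omega_{ss}&=\Omega_{as}\Omega_{bu}-\Omega_{ab}\Omega_{su}+\nabla F_{ab}\cdot\nabla\Omega_s-\nabla F_{as}\cdot\nabla\Omega_b.\label{s2}
\end{align}
At $s=0$ define
$$
p=\Omega_u,\qquad Y=\nabla\Omega,\qquad S=\Omega_s,\qquad Z=-u\,\pt+Y-S\in Q .
$$
Let $R(t)$ be the radius of convergence of $p$ in $u$. It is positive because $W_B\le GW_B$, and finite by (P1). Since $p$ has non-negative coefficients, $z=2p$ can replace $u$ as a coordinate on $\{0<u<R(t)\}$. We write $u=U(t,z)$ for the inverse function. Derivatives in the coordinates $(t,z)$ are denoted by $\partial_a$ and by a prime, and we put $I=Z'$.

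\begin{lemma}\label{linear}
There is a constant $\kappa$ such that, for $a\in V$,
\begin{gather}
\partial_aZ=2a\star Z',\qquad (z+c)\star Z'=(\tfrac12-\mu)Z,\label{ode}\\
uS_u=Y\cdot\nabla p-\kappa p_u+3S.\label{vir}
\end{gather}
Moreover, $\langle z+c,I\rangle=u/2$, and
\begin{equation}\label{convex}
\langle y\star y,I'\rangle\ge0\quad\text{for all }y\in\R\oplus V\text{ with }\langle y,I\rangle=0 .
\end{equation}
\end{lemma}

{\bf Proof.}
The $s$-derivative of (\ref{s1}) minus the $u$-derivative of (\ref{s2}) is the $b$-derivative of the identity
\begin{equation}\label{s3}
0=\Omega_{au}\Omega_{su}-\Omega_{as}\Omega_{uu}+\nabla F_{as}\cdot\nabla\Omega_u+F_{ass}.
\end{equation}
No term here is constant in $t$, so (\ref{s3}) holds. Consequently
$$
a\star Z_u=p_uZ_a-p_aZ_u .
$$
Indeed, paired with $b$ this is (\ref{s1}), paired with $\pt$ it is (\ref{s3}), and paired with $1$ it is trivial. This is the first equation of (\ref{ode}). The second is the case $a=c$, because $p_c=up_u+2p$ and $Z_c=uZ_u+(1-2\mu)Z$. Paired with $1$, the second equation gives $\langle z+c,I\rangle=u/2$. Paired with $c$, it expresses $S_u$ through $p$, $Y$ and the first derivatives of $p$; in particular, $S$ converges for $|u|<R(t)$.

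Differentiating (\ref{ode}) gives
\begin{equation}\label{odeI}
(z+c)\star I'=(-\tfrac12-\mu)I .
\end{equation}
Hence $\langle I,(z+c)\star I\rangle$ does not depend on $z$. By (\ref{comm}), its derivative along $a$ is
$$
2\langle a\star I,I\rangle+4\langle a\star I,\mu I\rangle+4\langle a\star I,(-\tfrac12-\mu)I\rangle=0 .
$$
So $\langle Z_u,(1-2\mu)Z\rangle=\kappa p_u$ with a constant $\kappa$, which is (\ref{vir}).

The elements $y$ in (\ref{convex}) are those of the form $a+p_a$. Differentiate the identity $U(t,2p)=u$ twice along $a$, using $U=-\langle1,Z\rangle$ and (\ref{ode}). The result is $\langle y\star y,I'\rangle=\frac12U'p_{aa}\ge0$.
\proofend

We now write the system for $\widetilde\Sig$. Let $E$ be the exceptional class, and take the parameter $t+(\log x)E$ with $t\in V$. At $s=0$ the potential of $\widetilde\Sig$ is $x^{-1}$ plus a power series in $x$; let $v$ be the $x$-derivative of this power series. The vector $Z$ of $\widetilde\Sig$ is then
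$$
\widetilde Z+(x^{-1}-xv)E,\qquad\widetilde Z=-u\,\pt+\widetilde Y-\widetilde S\in Q .
$$
The functions $\widetilde p,\widetilde U,\widetilde Y,\widetilde S$ reduce to $p,U,Y,S$ at $x=0$. Since $q^E=x^{-2}$, the quantum product of two elements of $Q$ changes by $O(x^2)$, and
\begin{equation}\label{EE}
E\star E=-\pt+x^{-2}E+O(x^2),\qquad E\star y=\langle\pt,y\rangle E+O(x^2)\quad(y\in Q).
\end{equation}
Thus the equations (\ref{ode}) for $\widetilde\Sig$ give
\begin{gather}
v'=\tfrac12-x\widetilde S'+x^2L,\qquad(z+c)\star\widetilde Z'=(\tfrac12-\mu)\widetilde Z+xL,\label{blow1}\\
\partial_x\widetilde Z=2v'\,\pt+xL,\qquad\partial_x\widetilde U=-2v'.\label{blow2}
\end{gather}
Each $L$ stands for an expression linear in $v,v',\widetilde Z'$, with coefficients polynomial in $x,z$ and entire in $t$.

\section{Exact asymptotics}

\subsection{Main theorem}

\begin{theorem}\label{main}
Let $\Sig$ be one of the surfaces listed in Section~\ref{system}. There are real-analytic functions $\lambda,C_0,C_1,\dots$ on the ample cone of $V$ such that, for $B\in\Lambda$ and $k=c_1(\Sig)\cdot B\to\infty$,
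\begin{equation}\label{expansion}
W_{\Sig,B}\sim(k-2)!\;e^{\lambda(B)}\,k^{-1-\rho/2}\sum_{i\ge0}C_i(B)\,k^{-i},
\end{equation}
uniformly for $B/k$ in any compact subset of this cone. The function $\lambda$ is homogeneous of degree $1$ and strictly concave transversally to the rays. The $C_i$ are homogeneous of degree $0$, and $C_0>0$. For each such compact subset there is $\eps>0$ with
\begin{equation}\label{gap}
W_{\Sig,B}\le e^{-\eps k}\,GW_{\Sig,B}\qquad\text{for all large }k.
\end{equation}
In particular, for any real ample divisor $D$ and $d=c_1(\Sig)\cdot D$,
$$
\log W_{\Sig,nD}=dn\log n+\bigl(\lambda(D)+d\log d-d\bigr)n-\frac{\rho+5}2\log n+\mathrm{const}+O(1/n).
$$
\end{theorem}

The theorem also covers every real nef and big $D$. The curves orthogonal to $D$ are disjoint $(-1)$-curves. Contracting them makes $D$ ample on another surface of the list and preserves the invariants of $nD$.

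Put $h=-\log R$. This function is convex, and $h(t+\sigma c)=h(t)+\sigma$. The series
$$
P(t)=p(t,1)=\sum_{k_B\ge2}\frac{W_B}{(k_B-2)!}\,e^{t\cdot B}
$$
is holomorphic in the tube $\{h(\real t)<0\}$. Fix $t_0\in V$ with $h(t_0)=0$. We shall establish the following behavior of $P$ at the boundary points $t_0+i\theta$, where $\theta\in V/2\pi\Lambda^*$.
\begin{enumerate}
\item[(I)] Near $t_0$ the function $h$ is analytic, and $P=P_0-P_1\sqrt{-h}$ with $P_0,P_1$ holomorphic and $P_1(t_0)>0$.
\item[(II)] If $\theta\ne0$, each derivative of $P$ is bounded in the tube near $t_0+i\theta$.
\end{enumerate}
Section~\ref{regularity} shows that $Z$ is regular as a function of $z$. Properties (I) and (II) are proved in Sections~\ref{zero} and~\ref{nonzero}. We deduce (\ref{expansion}) in Section~\ref{coefficients} and (\ref{gap}) in Section~\ref{comparison}.

\subsection{Regularity}\label{regularity}

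The equation (\ref{odeI}) is singular where $-z$ is an eigenvalue of $c\,\star$, and this operator need not be diagonalizable. To handle such points, we let $q$ run over all complex characters. Put
$$
\Delta=\det(z+c\,\star),\qquad\vartheta=(z+c)^{-1}\star(dz+d\log q).
$$
By (\ref{comm}) and the symmetry of $\partial^q_a(b\,\star)$ in $a,b$, the system
\begin{equation}\label{connection}
d\Psi=\vartheta\star(\nu-\mu)\Psi
\end{equation}
is flat on $\{\Delta\ne0\}$ for every $\nu$; it is the second structure connection \cite{Du}. Equation (\ref{odeI}) is its restriction to a line $q=\mathrm{const}$, with $\nu=-\frac12$.

For generic $q$ the spectrum of $c\,\star$ is simple. This is clear for $\PP^2$ and $\PP^1\times\PP^1$. It persists under blowing up: by (\ref{EE}), as $q^E\to\infty$ one eigenvalue tends to infinity and the others tend to the old ones.

Define $\eu\in H$ by $\langle\eu,y\rangle=\operatorname{tr}(y\,\star)$, so that $\eu=\sum T_i\star T^i$ for dual bases $T_i,T^i$. The class $\eu$ annihilates nilpotent elements. As $c^2\ge2$, every curve with $k_B=1$ has $B^2=-1$. Noether's formula therefore gives
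$$
\eu+c\star c=12\,\pt+\beta
$$
with a scalar $\beta=\beta(q)$. Put $\Pi=\pt-(z^2-\beta)/12$; then
\begin{equation}\label{Pi}
12\,\Pi=\eu+(z+c)\star(c-z).
\end{equation}
For a solution $\Psi$ of (\ref{connection}) with $\nu=0$, put $\omega=\langle1,\Psi\rangle$ and $\eta=\langle\Pi,\Psi\rangle$. Since $\mu\Psi=\omega\Pi-\eta$, we obtain a flat system of rank two,
\begin{equation}\label{rank2}
d\omega=-\phi_0\omega+\phi_1\eta,\qquad d\eta=-\phi_2\omega+\phi_0\eta,
\end{equation}
where $\phi_0=\langle\vartheta,\Pi\rangle$, $\phi_1=\langle\vartheta,1\rangle$ and $\phi_2=\langle\vartheta,\Pi\star\Pi\rangle+d(z^2-\beta)/12$. By (\ref{comm}) and (\ref{Pi}),
\begin{equation}\label{phi0}
12\,\phi_0=d\log(q^c\Delta).
\end{equation}
Let $f_i$ be the coefficient of $dz$ in $\phi_i$.

\begin{lemma}\label{closed}
Fix any $q$ and any root $z_0$ of $\Delta$, and put $\zeta=z-z_0$.
\begin{enumerate}
\item[(i)] On the line $q=\mathrm{const}$, the point $z_0$ is a regular singular point of (\ref{connection}).
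\item[(ii)] If $\zeta^2f_1f_2$ has a finite limit at $z_0$, this limit is real and non-negative.
\item[(iii)] All the characters $\xi$ of the algebra $H$ with $\xi(c)=-z_0$ take the same value on $\eu$.
\end{enumerate}
\end{lemma}

{\bf Proof.}
We use two general theorems on flat connections with poles along a hypersurface in a complex manifold. If the singularities are regular at generic points of the hypersurface, they are regular on every curve not contained in it \cite[II.4.1]{De}. If the local monodromy is quasi-unipotent at generic points, it is quasi-unipotent on every such curve \cite{Ka}.

(i) At generic points of $\{\Delta=0\}$ the pole of (\ref{connection}) is simple, so the first theorem applies.

(ii) Since $\phi_0$ is closed, the flatness of (\ref{rank2}) means that
$$
\phi_1\wedge\phi_2=0,\qquad d\phi_1=-2\phi_0\wedge\phi_1,\qquad d\phi_2=2\phi_0\wedge\phi_2 .
$$
Hence the two-valued form $\phi=\sqrt{f_2/f_1}\,\phi_1$ is closed, and its square is $\phi_1\phi_2$. Consider the local system spanned by $\exp(\pm\int\phi)$ on the complement of $\{\Delta=0\}\cup\{f_1f_2=0\}$. At a simple root of $\Delta$ with idempotent $\epsilon$ we have $\langle\epsilon,1\rangle\,\eu\star\epsilon=\epsilon$, so $\phi$ has residue $\pm\frac1{12}$ by (\ref{Pi}). At generic points of the other components $\phi$ is bounded, and the monodromy has order at most two. By the second theorem, if $\zeta^2f_1f_2\to\varkappa\ne0$, then $\exp(2\pi i\sqrt\varkappa)$ is a root of unity. So $\varkappa>0$.

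(iii) Let $\xi_j=\langle v_j,\cdot\rangle$, $j=1,2$, be two distinct such characters. Then $y\star v_j=\xi_j(y)v_j$ for all $y$. As $H^2$ generates $H$, there is $a\in H^2$ with $\xi_1(a)\ne\xi_2(a)$. Apply $\partial^q_a$ to $[c\,\star,a\,\star]=0$ and take the matrix element between $v_1$ and $v_2$. By (\ref{comm}),
$$
(\xi_1(a)-\xi_2(a))^2\langle v_1,\mu v_2\rangle=0 .
$$
Finally, $\langle v_1,\mu v_2\rangle=\xi_1(\pt)-\xi_2(\pt)=(\xi_1(\eu)-\xi_2(\eu))/12$.
\proofend

We return to the real point $t_0$, where $R(t_0)=1$, and put $z_0=\lim_{u\to1}2p(t_0,u)$.

\begin{lemma}\label{regular}
The limit $z_0$ is finite, and $Z(t_0,z)$ is holomorphic at $z=z_0$.
\end{lemma}

{\bf Proof.}
At $z=\infty$ the second equation of (\ref{ode}) is Fuchsian, with exponents in $\frac12+\Z$. So $U$ cannot tend to $1$ there, and $z_0<\infty$.

The vector $I$ stays bounded as $z\to z_0$. Indeed, $U'=1/(2p_u)$ and $Y'=\nabla p/(2p_u)$, where $|\nabla p|\le Cp_c=C(up_u+2p)$. Then $S'$ is bounded by (\ref{ode}) paired with $c$.

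Suppose that $I$ is not holomorphic at $z_0$. Then $z_0$ is a root of $\Delta$, of some multiplicity $m\le\dim H\le10$. Put $r=m/12<1$. By (\ref{phi0}), $\zeta f_0\to r$.

{\it Step 1: the exponents.}
By Lemma~\ref{closed}(i), $I$ expands in terms $\zeta^\alpha\log^j\zeta$, the exponents lying in finitely many classes modulo $\Z$. Take a class containing a non-holomorphic term, and let $\alpha$ be the lowest exponent of such a term in this class. Boundedness gives $\real\alpha\ge0$ and $\alpha\ne0$.

Apply the monodromy minus the identity to the part of $I$ in this class. Then apply termwise the half-integration
$$
\zeta^b\longmapsto\frac{\Gamma(b+1)}{\Gamma(b+3/2)}\,\zeta^{b+1/2},
$$
extended to logarithms by differentiation in $b$. This operation commutes with $d/d\zeta$ and turns $\zeta\,d/d\zeta$ into $\zeta\,d/d\zeta-\frac12$. We thus get a solution $\Psi$ of (\ref{connection}) on our line, with $\nu=0$ and lowest exponent $\alpha+\frac12$.

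The function $f_1=c^2z^{-3}+O(z^{-4})$ is not identically zero and $\Psi$ is not constant, so $\omega\not\equiv0$. Let $\gamma$ be the lowest exponent of $\omega$. As $\real(\gamma+r)>0$, the first equation of (\ref{rank2}) shows that $\eta\not\equiv0$; let $\gamma'$ be its lowest exponent. Both exponents belong to $\alpha+\frac12+\Z_{\ge0}$, and by (\ref{rank2})
$$
\zeta^2f_1f_2=\zeta^2(\omega'/\omega+f_0)(f_0-\eta'/\eta)\longrightarrow(\gamma+r)(r-\gamma').
$$
By Lemma~\ref{closed}(ii) this limit is real and non-negative. Its imaginary part is $-\operatorname{Im}\alpha\cdot\real(\gamma+\gamma')$, so $\alpha$ is real. Next, $\gamma'\le r<1$. Hence $0<\alpha<\frac12$.

{\it Step 2: the leading coefficient.}
Choose the class with the least $\alpha$. As $z$ increases to $z_0$,
$$
I'=|\zeta|^{\alpha-1}\bigl|\log|\zeta|\bigr|^j(w+o(1)),\qquad 0\ne w\in Q ,
$$
and the leading coefficient of $\Psi$ is a non-zero multiple of $w$. By (\ref{odeI}), $(z_0+c)\star w=0$.

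Given $y\in\R\oplus V$, apply (\ref{convex}) to $y-\frac2u\langle y,I\rangle(z+c)$ and pass to the limit. This gives $\langle y\star y,w\rangle\ge0$. The inequality extends to all $y\in Q$, because $Q$ is spanned by $\R\oplus V$ and $c\star(z_0+c)$. A functional on a finite-dimensional commutative real algebra which is non-negative on squares is a non-negative combination of real characters. The characters occurring in $\langle\cdot,w\rangle$ vanish on $z_0+c$ and extend to $H$. Let $\eu_0$ be the common value from Lemma~\ref{closed}(iii). Then, at $z=z_0$,
$$
\langle1,w\rangle>0,\qquad 12\,\langle\Pi,w\rangle=\eu_0\langle1,w\rangle .
$$
So $\gamma=\alpha+\frac12$ and $\eta/\omega\to\eu_0/12$, while the first equation of (\ref{rank2}) gives $\zeta f_1\,\eta/\omega\to\gamma+r\ne0$.

Since $\gamma'<1$, we have $\gamma'=\gamma$. Hence $f_1$ has a simple pole and $\eu_0\ne0$. Thus $\eu$ is invertible on the generalized eigenspace of $-z_0$. This eigenspace therefore has no nilpotents. It is spanned by $m$ idempotents $\epsilon$, each with $\langle\epsilon,1\rangle=1/\eu_0$. So $\zeta f_1\to m/\eu_0$ and $\gamma+r=m/12$, that is, $\gamma=0$. This contradicts $\gamma>\frac12$.
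\proofend

\subsection{Case $\theta=0$}\label{zero}

Fix a small $u_1>0$ such that $z_1=2p(t_0,u_1)$ is not a root of $\Delta$.

\begin{lemma}\label{fold}
The functions $\widetilde Z$ and $v$ of $(t,z,x)$ are holomorphic in a neighborhood of $\{t_0\}\times[z_1,z_0]\times\{0\}$. At $(t_0,z_0)$ one has $U'=0$ and $U''<0$.
\end{lemma}

{\bf Proof.}
The functions are holomorphic near $(t_0,z_1,0)$. By Lemma~\ref{regular}, $Z(t_0,z)$ is holomorphic in a convex neighborhood $\mathcal U$ of $[z_1,z_0]$. All the Taylor coefficients of $\widetilde Z$ and $v$ in $(t-t_0,x)$ extend to $\mathcal U$. This follows by induction from the first equations of (\ref{ode}), (\ref{blow1}) and (\ref{blow2}).

Take a contour in $\mathcal U$ surrounding the segment, and join it to $z_1$ by a path, avoiding the roots of $\Delta$. Along the path and the contour, (\ref{blow1}) is a non-singular linear differential system depending holomorphically on $(t,x)$ near $(t_0,0)$. So the Taylor series converges uniformly on the contour, and inside it by the maximum principle. This proves the first assertion.

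By Pringsheim's theorem $p(t_0,u)$ is singular at $u=1$, so $U'(z_0)=0$. Suppose that $U'$ vanishes at $z_0$ to order $j\ge2$. Then $\langle1,I\rangle=\langle1,I'\rangle=0$ at $z_0$. The inequality (\ref{convex}) holds there by continuity, with equality for $y=1$. Hence $I'$ is orthogonal to all the $y$ in (\ref{convex}). It is also orthogonal to $z_0+c$ by (\ref{odeI}), and so to the whole of $\R\oplus V$. Thus $I'=-S''$ is a scalar. The $V$-component of (\ref{odeI}) now reads $S''c=\frac12Y'$, and $c\cdot Y'=\langle z_0+c,I\rangle=\frac12$. So $S''(z_0)>0$.

By (\ref{blow1}) and (\ref{blow2}),
\begin{equation}\label{Ux}
\widetilde U=U-x+x^2S'+O(x^3).
\end{equation}
For small $x>0$ we get $\widetilde U'>0$ on $[z_1,z_0]$. By (P2) and Pringsheim's theorem, the series $\widetilde p$ converges on the corresponding interval of $u$. Therefore $\widetilde p_{uu}=-\widetilde U''/(2\widetilde U'^3)$ is non-decreasing on $[z_1,z_0]$. But by (\ref{Ux}) it is $O(x^{-4})$ at $z_0$, and of exact order $x^{-4-2/j}$ at $z_0-x^{2/j}$. This contradiction shows that $U''(z_0)\ne0$, and the sign follows from $U'>0$ on $[z_1,z_0)$.
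\proofend

Let $\widetilde R(t,x)$ be the critical value of $\widetilde U$ at its critical point near $z_0$. It is holomorphic near $(t_0,0)$. By Lemma~\ref{fold}, the functions $\widetilde p,\widetilde Y,v,\widetilde S$ are holomorphic in $t$, $x$ and $(\widetilde R-u)^{1/2}$, and the square root enters $\widetilde p$ with a negative coefficient. By Pringsheim's theorem, $\widetilde R$ is the radius of convergence of $\widetilde p$ for real $t$ and $x\ge0$. Setting $x=0$ and $u=1$, we obtain~(I).

\subsection{Case $\theta\ne0$}\label{nonzero}

Put $t_1=t_0+i\theta$. The idea is that $\widetilde p$ satisfies a transport equation whose characteristic through $(t_1,0)$ enters the domain of convergence as $x$ grows.

In this section all functions are evaluated at $u=1$, and derivatives are taken in the coordinates $(t,u,x)$. Put $\mathbf f=(\widetilde p,\widetilde Y,v,\widetilde S)$ and $\delta=\log\widetilde R(\real t,x)$. We work near $(t_1,0)$ in the region $x\ge0$, $\delta>0$.

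Note that $v_u=\widetilde p_x$. Homogeneity, the equation (\ref{vir}) for $\widetilde\Sig$, and (\ref{blow1}) give
\begin{align*}
\widetilde p_u&=\widetilde p_c-x\widetilde p_x-2\widetilde p,\\
\widetilde S_u&=\widetilde Y\cdot\nabla\widetilde p+(1-x^2v)\widetilde p_x-\widetilde\kappa\,\widetilde p_u+3\widetilde S,\\
\widetilde p_x&=\widetilde p_u-x\widetilde S_u+2x^2\,\widetilde p_uL,
\end{align*}
where $\widetilde p_uL$ is affine in $\widetilde p_u,\widetilde p_x,\nabla\widetilde p,\widetilde S_u$. For bounded $\mathbf f$ and small $x$, these equations express $\widetilde p_u,\widetilde p_x,\widetilde S_u$ as affine functions of $\nabla\widetilde p$ with coefficients holomorphic in $(t,x,\mathbf f)$. In particular,
\begin{equation}\label{transport}
(\mathcal X+2)\,\widetilde p=xb_0,\qquad\mathcal X=\partial_x-\partial_c+x\,b\cdot\nabla,
\end{equation}
where $b_0,b$ are holomorphic in $(t,x,\mathbf f)$ and $b=\widetilde Y-(\widetilde\kappa-2)c+O(x)$.

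For a non-integer $\alpha>0$, write $f\in C^\alpha$ if $\nabla^jf=O(\delta^{\min(0,\alpha-j)})$ near $(t_1,0)$ for each $j\ge0$. This class is stable under products and under composition with holomorphic functions. It is enough to check the bounds for $j>\alpha$, since the others follow by integration along $-c$. We also have the following criterion.
\begin{enumerate}
\item[($*$)] If $f$ is one of $\widetilde Y,v,\widetilde S$, and $\nabla^jf_u=O(\delta^{\alpha-1-j})$ for $j>\alpha$, then $f\in C^\alpha$.
\end{enumerate}
Indeed, $f_u=(\partial_c-x\partial_x-\mathrm{const})f$ by homogeneity, and $\delta$ grows with unit speed along the curves $\sigma\mapsto(t-\sigma c,xe^\sigma)$.

\begin{lemma}\label{smooth}
One has $\mathbf f\in C^\alpha$ for arbitrarily large $\alpha$.
\end{lemma}

{\bf Proof.}
By (P2), the derivatives of $\widetilde p,\widetilde Y,v$ at $t$ are majorized by derivatives at $\real t$, which are known from Section~\ref{zero}. So these functions lie in $C^{1/2}$, and the derivatives of order $j$ of $\widetilde p_u,\widetilde p_x,\nabla\widetilde p$ are $O(\delta^{-1/2-j})$. Equation (\ref{ode}) for $\widetilde\Sig$, paired with $c$, gives the same bound for $\widetilde S_u$. By ($*$), $\mathbf f\in C^{1/2}$. In particular, $\mathbf f$ is continuous up to $\delta=0$.

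Next we estimate the derivative $\dot\delta$ along the characteristics $\dot x=1$, $\dot t=-c+xb$. By (\ref{Ux}), $\partial_x\widetilde R=-1$ at $x=0$. Hence
$$
(\partial_x-\partial_c)\delta=1-e^{-\delta}+xG
$$
with $G$ analytic in $(\real t,x)$. At real points $\widetilde p$ has a square root singularity along $\delta=0$, so (\ref{transport}) forces $\mathcal X$ to be tangent to this hypersurface. Thus $G(t_0,0)=b(t_0,0)\cdot\nabla h(t_0)$. Near $(t_1,0)$ we therefore have $\dot\delta\ge x(\tau+o(1))$, where
\begin{align*}
\tau&=\bigl(Y(t_0)-\real Y(t_1)\bigr)\cdot\nabla h(t_0)\\
&=\sum_B\frac{W_B\,e^{t_0\cdot B}}{(k_B-1)!}\,\bigl(1-\cos(\theta\cdot B)\bigr)\,B\cdot\nabla h(t_0).
\end{align*}
The class $\nabla h(t_0)=\lim_{u\to1}\nabla p/p_u$ is nef and non-zero. Ample classes generate $\Lambda$ and have $W_B>0$. Since $\theta\ne0$, it follows that $\tau>0$. So $\dot\delta\ge\tau x/2$. The characteristics starting near $(t_1,0)$ thus stay in our region up to a fixed small value of $x$, at which $\delta$ is bounded away from zero.

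Fix an irrational $\eps\in(0,\frac12)$, and suppose that $\mathbf f\in C^\alpha$ for a positive integer multiple $\alpha$ of $\eps$. Apply $\nabla^j$ with $j>\alpha+\eps$ to (\ref{transport}):
$$
\bigl|(\mathcal X+2)\nabla^j\widetilde p\bigr|\le Cx\Bigl(|\nabla^jb_0|+\sum_{i=1}^j|\nabla^ib|\,|\nabla^{j+1-i}\widetilde p|\Bigr)=O\bigl(x\,\delta^{\alpha+\eps-1-j}\bigr).
$$
Integrating along the characteristics and using $x\le2\dot\delta/\tau$, we get $\nabla^j\widetilde p=O(\delta^{\alpha+\eps-j})$. So $\widetilde p\in C^{\alpha+\eps}$. The functions $\widetilde Y_u,v_u,\widetilde S_u$ are affine in $\nabla\widetilde p$ with coefficients in $C^\alpha$. By ($*$), $\mathbf f\in C^{\alpha+\eps}$, and the lemma follows by induction.
\proofend

Setting $x=0$, we obtain (II).

\subsection{Coefficients}\label{coefficients}

By (P1), the function $t\mapsto t\cdot B$ is bounded above on $\mathcal D=\{h\le0\}$ for each ample $B\in\Lambda$, hence for each $B$ in the ample cone of $V$. This cone is open. Therefore $\mathcal D$ contains no line, and the supremum is attained at a boundary point $t(B)$, where $\nabla h=B/k_B$.

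The Hessian of $h$ at a boundary point $t_0$ is positive definite on the tangent hyperplane. To see this we use a Marcinkiewicz type argument. By (I), the holomorphic extension of $h$ has no zeros in the tube near $t_0$. Applied to $t-h(t)c$, this gives $\real h(t)\le h(\real t)$. Let $a\ne0$ be tangent to $\partial\mathcal D$ at $t_0$. Since $h$ is analytic and convex on $V$, and $\mathcal D$ contains no line, $h(t_0+\sigma a)=A\sigma^j+\dots$ with $A>0$ and $j$ even. Taking $\arg\sigma=2\pi/j$ gives $1\le\cos^j(2\pi/j)$, so $j=2$.

It follows that $t(B)$ is unique and analytic in $B$, and that $\lambda(B)=-t(B)\cdot B$ has the properties stated in Theorem~\ref{main}.

The rest is the usual extraction of coefficients at a smooth singular point, cf.~\cite{BR}. With $t=t(B)$ and $k=k_B$, the number $W_Be^{-\lambda(B)}/(k-2)!$ is the mean value of $P(t+i\theta)e^{-i\theta\cdot B}$ over $V/2\pi\Lambda^*$. By (I), (II) and integration by parts, we may replace $P$ by $-P_1\sqrt{-h}$ times a smooth cut-off near $\theta=0$. The error is $O(k^{-N})$ for every $N$.

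Write $\theta=\sigma c+\psi$ with $\psi\cdot B=0$. Then $\theta\cdot B=k\sigma$ and $h(t+i\theta)=i\sigma+h(t+i\psi)$. By Hankel's formula, the integral over $\sigma$ has the expansion
$$
\sqrt\pi\,k^{-3/2}\,e^{k\,h(t+i\psi)}\bigl(A_0(\psi)+A_1(\psi)k^{-1}+\dots\bigr)+O(k^{-N}),
$$
uniformly for small $\psi$, with analytic $A_j$ and $A_0(0)=P_1(t)>0$. Here $h(t+i\psi)=-\frac12h''(\psi,\psi)+O(|\psi|^3)$. Laplace's method in the $\rho-1$ variables $\psi$ now gives (\ref{expansion}). All the estimates are locally uniform in $t$, hence in $B/k$.

\subsection{Comparison with Gromov-Witten invariants}\label{comparison}

Let $B$ be ample. Its orthogonal complement in $H^2(\Sig;\R)$ is negative definite, of dimension $9-c^2$. Take (\ref{km}) for $a=c$, and subtract (\ref{km}) for each vector $a$ of an orthogonal basis of this complement with $a^2=-1$. We get
$$
18(k-1)(k-2)(k-3)\,g_B=\sum_{B_1+B_2=B}(B_1\cdot B_2)\,K(B_1,B_2)\,g_{B_1}g_{B_2},
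$$
$$
K=k_1^2l_2+k_2^2l_1-(k_1-k_2)^2+(k-2)(k-3)\Bigl(\frac{(B\cdot B_1)^2}{B^2}-B_1^2\Bigr).
$$
All the terms are non-negative. For $k_1,k_2\ge2$ this follows from the Hodge index theorem. If $k_1=1$, the first three summands of $K$ add up to $-(k-2)(k-3)$, while $B_1^2=-1$. The case $k_2=1$ is symmetric.

Let $B/k$ vary in a compact subset of the ample cone of $V$. Keep only the terms with
$$
B_1\in\Lambda,\qquad k/3\le k_1\le2k/3,\qquad|B_1-(k_1/k)B|\le\sqrt k .
$$
Their number is of order $k^{(\rho+1)/2}$. For each of them, $(B_1\cdot B_2)K$ is at least of order $k^5$, and $\lambda(B_1)+\lambda(B_2)=\lambda(B)+O(1)$. By (\ref{expansion}), $W_B/(k-1)!$ is of exact order $e^{\lambda(B)}k^{-2-\rho/2}$. Hence the ratios $r_B=GW_B/W_B\ge1$ satisfy
$$
r_B\ge\mathrm{const}\cdot\sqrt k\;\min r_{B_1}r_{B_2},
$$
the minimum being taken over the retained terms.

So, for $k\ge k_0$, some retained decomposition has $r_B\ge2r_{B_1}r_{B_2}$. Repeat this step until all the pieces have degree less than $k_0$. The degrees decrease geometrically, so the directions move by $O(k_0^{-1/2})$ in total. For large $k_0$ they stay in a fixed, slightly larger compact set. There are at least $k/k_0$ pieces, whence $r_B\ge2^{k/k_0-1}$. This gives (\ref{gap}) and completes the proof of Theorem~\ref{main}.

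\end{document}
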